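\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Esm}{\mathbf{E}^{\mathrm{sm}}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Real}{\operatorname{Re}}

\title{The average rank of an abelian variety\\ on curves of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $k$ be a finite field with $q$ elements, and let $W$ be a smooth, geometrically connected, closed subvariety of a projective space over $k$, of dimension $m\geq2$. Let $A$ be an abelian variety of dimension $g$ over the function field $K$ of $W$. For large $d$, it has good reduction at the generic point of every smooth curve $C$ cut out on $W$ by $m-1$ hypersurfaces of degree $d$. Write $A(k(C))$ for the Mordell--Weil group of this reduction.
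\medskip

Over larger ground fields, and under various hypotheses, restriction to a sufficiently general curve preserves the rank. See Fakhruddin \cite{Fakhruddin} and Graber and Starr \cite{GS} for uncountable fields, Keller \cite{Keller} for infinite finitely generated fields, and Kahn and Liu \cite{KL} for the injectivity of specialization. Over a finite field the ranks can be unbounded, as on the Fermat curves \cite{TS}, and the signs of the functional equations lead one to expect a jump on a positive proportion of curves. The question is then whether the rank is bounded on average.
\medskip

De Jong and Katz \cite{dJK} and Katz \cite{Katz} computed average analytic ranks in related families by letting $q$ tend to infinity. For fixed $q$ and growing genus, zeros near the central point have been studied for covers of the line of bounded degree \cite{Rudnick,BCDGL}. In the present family, Brumer's explicit formula \cite{Brumer} bounds each rank by $O(d^{m}/\log d)$, and Poonen's interpolation lemma \cite{Poonen} leads to $O(d^{m-1})$ on average. To our knowledge no bound independent of $d$ was known, even for an elliptic curve over $k(x,y)$ restricted to plane curves.
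\medskip

We prove such a bound for all $k$, $W$ and $A$. As $d\to\infty$, the average rank of $A(k(C))$ is at most
$$
\rho+\bigl(1+(m-1)\,m!\,4^{m}\bigr)g+o(1),
$$
where $\rho$ is the analytic rank of $A$ over $K$. On a surface this is $\rho+33g+o(1)$. All the moments of the rank are bounded as well (Theorem \ref{main}). It follows that an abelian variety over a global function field gains bounded rank, on average, in the extensions defined by random polynomials of large degree (section \ref{extensions}). The new ingredient is a count of the closed points, of degree up to a constant times $d^{m}$, that fail to impose independent conditions on hypersurfaces.

\section{Complete intersection curves}

Let $\nu$ be the degree of $W$, and let $R_{j}\subset H^{0}(W,\cO(j))$ be the space of restrictions to $W$ of forms of degree $j$. Its dimension $N_{j}$ is asymptotic to $\nu j^{m}/m!$. For $u\in R_{j}$, let $V(u)\subset W$ be the zero scheme of $u$.
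\medskip

Choose $f=(f_{1},\ldots,f_{m-1})$ uniformly in $R_{d}^{m-1}$ and put
$$
C_{f}=V(f_{1})\cap\cdots\cap V(f_{m-1}).
$$
Probabilities and expectations are written $\Prob$ and $\E$. Let $\cS_{d}$ be the event that $C_{f}$ is a smooth curve. The averages in the introduction are the expectations $\Esm$ conditional on $\cS_{d}$.
\medskip

For $e\geq0$, let $\cS_{d,e}\supset\cS_{d}$ be the event that $C_{f}$ is smooth of dimension $1$ at each of its closed points of degree $\leq e$. It depends only on the restrictions of $f$ to the first-order neighbourhoods in $W$ of the closed points of degree $\leq e$.

\begin{theorem}[Poonen \cite{Poonen} for $m=2$; Bucur and Kedlaya \cite{BK} in general]\label{bertini}
There are numbers $0<p_{x}\leq1$, indexed by the closed points of $W$, such that
$$
\lim_{d\to\infty}\Prob(\cS_{d})=\prod_{x}p_{x}>0,
\qquad
\lim_{d\to\infty}\Prob(\cS_{d,e})=\prod_{\deg x\leq e}p_{x}.
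$$
\end{theorem}

From now on $d$ is sufficiently large. Implied constants never depend on $d$, on $f$, or on the integer $n$ used below.

\begin{lemma}\label{koszul}
For $f\in\cS_{d}$, the curve $C_{f}$ is geometrically connected, its degree is $\nu d^{m-1}$, and its canonical degree is $(m-1)\nu d^{m}+O(d^{m-1})$. If $b\leq d/2$, no nonzero element of $R_{b}$ vanishes on $C_{f}$.
\end{lemma}

\begin{proof}
The degrees come from B\'ezout's theorem and adjunction. The ideal $\mathcal{I}$ of $C_{f}$ has a Koszul resolution whose $i$-th term, for $1\leq i\leq m-1$, is a sum of copies of $\cO_{W}(-id)$. We have $H^{i}(W,\cO(-j))=0$ for $i<m$ and $j$ large. Hence $H^{0}(\mathcal{I}(b))=H^{1}(\mathcal{I}(b))=0$ for $0\leq b\leq d/2$. The vanishing of $H^{0}$ is the last assertion, and the case $b=0$ gives $H^{0}(C_{f},\cO)=k$.
\end{proof}

\section{Reminders on $\ell$-adic sheaves}

Fix a prime $\ell$ not dividing $q$, and identify $\overline{\mathbb{Q}}_{\ell}$ with $\mathbb{C}$. Cohomology is taken over $\overline{k}$, and Frobenius means geometric Frobenius.
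\medskip

Let $U\subset W$ be the complement of a hypersurface section. Let $\cF$ be a lisse $\overline{\mathbb{Q}}_{\ell}$-sheaf on $U$ of rank $r$, pure of weight $0$: all Frobenius eigenvalues at closed points have absolute value $1$. By Deligne \cite[3.3.4]{Deligne}, the eigenvalues on $H^{i}_{c}$ of any subvariety of $U$, with coefficients in $\cF$, have absolute value at most $q^{i/2}$.
\medskip

For $f\in\cS_{d}$, Lemma \ref{koszul} shows that $U_{f}=C_{f}\cap U$ is a nonempty affine curve. Write the eigenvalues of Frobenius, with multiplicities, as
$$
q^{1/2}\alpha_{j}\ \hbox{ on }H^{1}_{c}(U_{f},\cF),
\qquad
q^{m-1/2}\beta_{i}\ \hbox{ on }H^{2m-1}_{c}(U,\cF).
$$
Thus $|\alpha_{j}|\leq1$ and $|\beta_{i}|\leq1$. Put
$$
\rho_{f}=\#\{j\mid\alpha_{j}=1\},\qquad \rho=\#\{i\mid\beta_{i}=1\}.
$$
Shrinking $U$ only adds eigenvalues of smaller absolute value, so these numbers can be computed on any dense open set where $\cF$ is lisse. The number $\rho_{f}$ is the order of vanishing at the central point of the $L$-function of $\cF$ on $C_{f}$.

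\begin{theorem}[Esnault and Kerz {\cite[Proposition 3.9]{EK}}]
There is an effective divisor $\Delta$ supported on $W\setminus U$ such that, for every smooth connected curve $C\subset W$ meeting $U$, the Swan conductor of $\cF|_{C\cap U}$ is at most $\Delta|_{C}$.
\end{theorem}

Both this conductor and the number of points of $C_{f}\setminus U_{f}$ are therefore $O(d^{m-1})$. The Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{betti}
\rho_{f}\leq B_{f}:=\dim H^{1}_{c}(U_{f},\cF)\leq r(m-1)\nu d^{m}+O(d^{m-1}).
\end{equation}

Given the abelian variety $A$, choose $U$ so that $A$ extends to an abelian scheme over $U$. Let $V_{\ell}$ be its rational Tate module and take $\cF=V_{\ell}^{\vee}(1/2)$, which has weight $0$ and rank $r=2g$. The analytic rank of $A$ over $K$ is by definition the corresponding number $\rho$.

\begin{theorem}[Tate \cite{Tate}]\label{tate}
For this sheaf, $\rk A(K)\leq\rho$ and $\rk A(k(C_{f}))\leq\rho_{f}$.
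\end{theorem}

Indeed, let $T$ be any smooth geometrically connected variety over $k$ carrying an abelian scheme. Kummer theory embeds the group of sections, tensored with $\mathbb{Q}_{\ell}$, in the Frobenius invariants of $H^{1}(T,V_{\ell})$; here one uses that $H^{0}(T,V_{\ell})$ has weight $-1$. Poincar\'e duality gives the inequalities. Tate's conjectures predict that they are equalities.

\section{The explicit formula}

For a closed point $x\in U$ and an integer $n\geq1$, put
$$
a_{n}(x)=\deg x\cdot\operatorname{tr}\bigl(\mathrm{Frob}_{x}^{\,n/\deg x},\cF_{\overline{x}}\bigr)
$$
if $\deg x$ divides $n$, and $a_{n}(x)=0$ otherwise. Then $|a_{n}(x)|\leq r\deg x$. We compare the sum of these numbers over $C_{f}$ with their sum over $U$ by setting
$$
D_{n}(f)=q^{-n/2}\sum_{x\in U}a_{n}(x)\bigl(\mathbf{1}_{x\in C_{f}}-q^{-(m-1)n}\bigr).
$$

Let $f\in\cS_{d}$. The spaces $H^{2}_{c}(U_{f},\cF)(1)$ and $H^{2m}_{c}(U,\cF)(m)$ are the coinvariants of $\cF$ under the geometric fundamental groups of $U_{f}$ and $U$. The first surjects onto the second. Let $\gamma_{l}$ be the Frobenius eigenvalues on the kernel. There are at most $r$ of them, and they have absolute value $1$. We call $f$ \emph{exceptional} if the kernel is nonzero.
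\medskip

Apply the trace formula to $U_{f}$ and to $U$. We have $H^{0}_{c}(U_{f},\cF)=0$, and the groups $H^{i}_{c}(U,\cF)$ with $i\leq2m-2$ contribute $O(q^{(m-1)n})$ to the sum over $U$. Hence
\begin{equation}\label{explicit}
D_{n}(f)=-\sum_{j}\alpha_{j}^{n}+\sum_{i}\beta_{i}^{n}+q^{n/2}\sum_{l}\gamma_{l}^{n}+O(q^{-n/2}).
\end{equation}

To extract $\rho_{f}$ we use the Fej\'er kernel, following Brumer \cite{Brumer}. For an integer $M\geq1$ put
$$
w_{n}=1-\frac{n}{M},\qquad \Phi(z)=1+2\Real\sum_{n=1}^{M}w_{n}z^{n}.
$$
On the unit circle $\Phi(z)=M^{-1}|1+z+\cdots+z^{M-1}|^{2}$. Being harmonic, $\Phi$ is nonnegative on the closed unit disc. We have $\Phi(1)=M$, and Abel summation shows that $\Phi(z)$ is bounded independently of $M$ for any other fixed $z$ in that disc.

It follows that $M\rho_{f}\leq\sum_{j}\Phi(\alpha_{j})$ and $\sum_{i}\Phi(\beta_{i})=M\rho+O(1)$. If $f\in\cS_{d}$ is not exceptional, \eqref{explicit} now gives
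\begin{equation}\label{fejer}
\rho_{f}\leq\rho+\frac{B_{f}}{M}-\frac{2}{M}\Real\sum_{n=1}^{M}w_{n}D_{n}(f)+O\Bigl(\frac{1}{M}\Bigr).
\end{equation}
In view of \eqref{betti}, we need to control $D_{n}$ for $n$ up to a constant times $d^{m}$.

\section{Free points}

\begin{definition}
A finite subscheme $Z\subset W$ is free in degree $t\geq0$ if the map $R_{t}\to H^{0}(Z,\cO(t))$ is surjective.
\end{definition}

A connected subscheme that is free in degree $t$ is free in every larger degree: multiply by a coordinate that is invertible on it. Every finite subscheme of length at most $t+1$ is free in degree $t$ \cite[Lemma 2.1]{Poonen}. This cannot be improved for subschemes of a line, and by itself it only allows $M$ to be of order $d$.

\begin{lemma}\label{independence}
Let $Z_{1},\ldots,Z_{h}$ be disjoint connected finite subschemes of $W$, with $Z_{i}$ free in degree $t_{i}$. Their union is free in every degree $d\geq\sum_{i}(t_{i}+1)$.
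\end{lemma}

\begin{proof}
Let $\mathcal{I}_{j}$ be the ideal of $Z_{j}$ in the ambient projective space. Freeness gives $H^{1}(\mathcal{I}_{j}(t_{j}))=0$. For $i\geq2$ we have $H^{i}(\mathcal{I}_{j}(t_{j}+1-i))=H^{i}(\cO(t_{j}+1-i))=0$. By Castelnuovo--Mumford regularity \cite[Lecture 14]{Mumford}, $\mathcal{I}_{j}(t_{j}+1)$ is generated by its global sections.

So for $i\neq j$ there is a form of degree $t_{j}+1$ that vanishes on $Z_{j}$ and is invertible on $Z_{i}$. Fix $i$ and take the product of these forms over $j\neq i$. The complementary degree is at least $t_{i}$. The multiples of degree $d$ of the product therefore take all possible values on $Z_{i}$, and they vanish on the other $Z_{j}$.
\end{proof}

Fix an even integer $s\geq2$, on which implied constants may depend, and set
$$
b=\Bigl\lfloor\frac{d}{2s}-\sqrt{d}\Bigr\rfloor,\qquad c=\lfloor\sqrt{d}\rfloor,\qquad t=2b+c,\qquad M=2N_{b}.
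$$
Then
\begin{equation}\label{parameters}
s(t+1)\leq d-\sqrt{d},\qquad M\sim\frac{2\nu d^{m}}{m!\,(2s)^{m}}.
\end{equation}
Let $\cG$ be the set of closed points of $U$ that are free in degree $t$. For $x\in\cG$ we have $\Prob(x\in C_{f})=q^{-(m-1)\deg x}$. The variable
$$
\xi_{x}=\mathbf{1}_{x\in C_{f}}-q^{-(m-1)\deg x}
$$
thus satisfies $\E(\xi_{x})=0$, $|\xi_{x}|\leq1$ and $\E(\xi_{x}^{2})\leq q^{-(m-1)\deg x}$.

\begin{corollary}\label{swise}
Fix $e\geq0$. For large $d$, any $s$ or fewer of the variables $\xi_{x}$ with $x\in\cG$ and $\deg x>e$, together with the event $\cS_{d,e}$, are mutually independent.
\end{corollary}

\begin{proof}
Apply Lemma \ref{independence} to these points and to the first-order neighbourhoods of the points of degree $\leq e$. The latter add a bounded amount to $\sum(t_{i}+1)$, which \eqref{parameters} allows.
\end{proof}

The contribution of $\cG$ to $D_{n}$ is $\Xi_{n}+\mu_{n}$, where
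\begin{align*}
\Xi_{n}&=q^{-n/2}\sum_{x\in\cG}a_{n}(x)\xi_{x},\\
\mu_{n}&=q^{-n/2}\sum_{x\in\cG}a_{n}(x)\bigl(q^{-(m-1)\deg x}-q^{-(m-1)n}\bigr).
\end{align*}
There are at most $\#W(\F_{q^{h}})/h$ closed points of degree $h$, and $\#W(\F_{q^{h}})=q^{mh}(1+O(q^{-h/2}))$. Pairwise independence gives
\begin{equation}\label{variance}
\E|\Xi_{n}|^{2}\leq r^{2}q^{-n}\sum_{h\mid n}h\,q^{-(m-1)h}\,\#W(\F_{q^{h}})=O(n).
\end{equation}
The number $\mu_{n}$ does not depend on $f$, and points of degree $n$ do not contribute to it. So
\begin{equation}\label{mean}
|\mu_{n}|\leq rq^{-n/2}\sum_{h\mid n,\ h<n}q^{-(m-1)h}\,\#W(\F_{q^{h}})=r\,\mathbf{1}_{2\mid n}+O(q^{-n/6}).
\end{equation}

\section{Outside the free locus}

Let $\mathcal{B}_{n}$ be the set of closed points of $W$ whose degree divides $n$ and which are not free in degree $t=2b+c$. The proof of the following estimate is postponed to section \ref{hilbert}.

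\begin{proposition}\label{nonfree}
For $1\leq n\leq M$ and any closed subscheme $Z\subset W$,
$$
\sum_{x\in\mathcal{B}_{n}\cap Z}\deg x\ \leq\ 2q^{(n-c)/2}\max_{0\neq u\in R_{b}}\#(Z\cap V(u))(\F_{q^{n}}).
$$
\end{proposition}

\begin{corollary}\label{approximation}
For $f\in\cS_{d}$ and $1\leq n\leq M$,
$$
D_{n}(f)=\Xi_{n}+\mu_{n}+O(d^{m}q^{-c/2}).
$$
\end{corollary}

\begin{proof}
The difference $D_{n}(f)-\Xi_{n}-\mu_{n}$ has absolute value at most
$$
rq^{-n/2}\Bigl(\sum_{x\in\mathcal{B}_{n}\cap C_{f}}\deg x+q^{-(m-1)n}\sum_{x\in\mathcal{B}_{n}}\deg x\Bigr).
$$
For $Z=C_{f}$, the maximum in the proposition is at most $b\nu d^{m-1}$, by Lemma \ref{koszul} and B\'ezout's theorem. For $Z=W$ it is $O(bq^{(m-1)n})$, because $V(u)$ has dimension $m-1$ and degree $b\nu$ \cite[Lemma 1]{LW}.
\end{proof}

Since $c=\lfloor\sqrt{d}\rfloor$, this error tends to $0$. We can now dispose of the exceptional curves. The use of a variance to detect them is borrowed from Poonen and Slavov \cite{PS}.

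\begin{corollary}\label{exceptional}
There is $\eta>0$ such that the exceptional $f\in\cS_{d}$ have probability $O(q^{-\eta d^{m}})$.
\end{corollary}

\begin{proof}
Put $n_{0}=\lfloor M/6^{r}\rfloor$, and let $f$ be exceptional. By Dirichlet's theorem on simultaneous approximation, there is $n\in\{n_{0},2n_{0},\ldots,6^{r}n_{0}\}$ such that $\Real\gamma_{l}^{n}\geq1/2$ for all $l$. Then \eqref{betti} and \eqref{explicit} give $\Real D_{n}(f)\geq q^{n/2}/2-O(d^{m})$.

By Corollary \ref{approximation} and \eqref{mean}, we get $|\Xi_{n}|\geq q^{n_{0}/2}/4$. By \eqref{variance} and Chebyshev's inequality, this has probability $O(Mq^{-n_{0}})$ for each of the $6^{r}$ values of $n$.
\end{proof}

\section{The main theorem}

For even $s\geq2$, put
$$
\kappa(m,s)=\tfrac12\bigl(1+(m-1)\,m!\,(2s)^{m}\bigr).
$$
We write $y_{+}=\max(y,0)$ and $(s-1)!!=1\cdot3\cdots(s-1)$.

\begin{theorem}\label{main}
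Let $\cF$ be a lisse sheaf on $U$ of rank $r$, pure of weight $0$. Then
$$
\limsup_{d\to\infty}\Esm(\rho_{f})\leq\rho+\kappa(m,2)\,r,
$$
and for every even $s\geq2$,
$$
\limsup_{d\to\infty}\Esm\Bigl(\bigl(\rho_{f}-\rho-\kappa(m,s)\,r\bigr)_{+}^{s}\Bigr)\leq(s-1)!!\,(5r)^{s}.
$$
In particular, every abelian variety $A$ over $K$, of dimension $g$ and analytic rank $\rho$, satisfies
$$
\limsup_{d\to\infty}\Esm\bigl(\rk A(k(C_{f}))\bigr)\leq\rho+\bigl(1+(m-1)\,m!\,4^{m}\bigr)g,
$$
and every moment of $\rk A(k(C_{f}))$ is bounded as $d\to\infty$.
\end{theorem}

\begin{proof}
By Theorem \ref{tate}, it suffices to prove the assertions about $\cF$. Put
$$
\Lambda=\frac{2}{M}\Real\sum_{n=1}^{M}w_{n}\Xi_{n}.
$$
By \eqref{betti} and \eqref{parameters}, and then by \eqref{mean},
$$
\frac{B_{f}}{M}\leq\frac{r}{2}(m-1)\,m!\,(2s)^{m}+o(1),
\qquad
\frac{2}{M}\sum_{n=1}^{M}w_{n}|\mu_{n}|\leq\frac{r}{2}+o(1).
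$$
Inserting Corollary \ref{approximation} into \eqref{fejer}, we obtain
\begin{equation}\label{key}
\rho_{f}\leq\rho+\kappa(m,s)\,r-\Lambda+o(1)
\end{equation}
uniformly for non-exceptional $f\in\cS_{d}$. For the exceptional $f$ we have $\rho_{f}=O(d^{m})$, so by Corollary \ref{exceptional} they contribute $o(1)$ to every moment of $\rho_{f}$.
\medskip

We next estimate the moments of $\Lambda$. Write $\Lambda=\sum_{x}\lambda_{x}\xi_{x}$, the sum being over the $x\in\cG$ of degree $\leq M$. The $\lambda_{x}$ are real and do not depend on $f$. If $\deg x=h$, then
$$
|\lambda_{x}|\leq\frac{2rh}{M}\sum_{j\geq1}q^{-jh/2}\leq\frac{7rh\,q^{-h/2}}{M}.
$$
Hence $\max_{x}|\lambda_{x}|=O(1/M)$, and for large $d$,
$$
\sum_{x}\lambda_{x}^{2}\,\E(\xi_{x}^{2})\leq\frac{49r^{2}}{M^{2}}\sum_{h=1}^{M}h\,q^{-mh}\,\#W(\F_{q^{h}})\leq25r^{2}.
$$

Fix $e\geq0$, and let $\Lambda_{e}$ be the part of $\Lambda$ coming from the points of degree $>e$. Then $\Lambda-\Lambda_{e}=O_{e}(1/M)$ for all $f$. Expand $\Lambda_{e}^{s}$ and apply Corollary \ref{swise}. A term in which some point occurs exactly once has expectation zero, so
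$$
\E(\Lambda_{e}^{s})\leq\sum_{\pi}\prod_{I\in\pi}\Bigl(\sum_{x}|\lambda_{x}|^{|I|}\,\E|\xi_{x}|^{|I|}\Bigr),
$$
where $\pi$ runs over the partitions of $\{1,\ldots,s\}$ without singletons. A block of size $2$ gives a factor at most $25r^{2}$, and a larger block gives $O(1/M)$. There are $(s-1)!!$ partitions into pairs. Thus
\begin{equation}\label{moments}
\E(\Lambda_{e}^{s})\leq(s-1)!!\,(5r)^{s}+o(1).
\end{equation}

It remains to condition on smoothness. Since $\Lambda_{e}^{s}\geq0$ and $\cS_{d}\subset\cS_{d,e}$, Corollary \ref{swise} gives
$$
\Esm(\Lambda_{e}^{s})\leq\frac{\E(\Lambda_{e}^{s}\mathbf{1}_{\cS_{d,e}})}{\Prob(\cS_{d})}
=\frac{\Prob(\cS_{d,e})}{\Prob(\cS_{d})}\,\E(\Lambda_{e}^{s}).
$$
Let $d\to\infty$ and then $e\to\infty$. Theorem \ref{bertini} and \eqref{moments} show that
$$
\limsup_{d\to\infty}\Esm(\Lambda^{s})\leq(s-1)!!\,(5r)^{s}.
$$
Together with \eqref{key}, this proves the second inequality of the theorem.
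\medskip

For the first, take $s=2$. Corollary \ref{swise} gives $\E(\Lambda_{e}\mathbf{1}_{\cS_{d,e}})=0$. By the Cauchy--Schwarz inequality,
$$
|\E(\Lambda_{e}\mathbf{1}_{\cS_{d}})|\leq\E(\Lambda_{e}^{2})^{1/2}\,\Prob(\cS_{d,e}\setminus\cS_{d})^{1/2}.
$$
The same two limits show that $\Esm(\Lambda)\to0$. The exceptional $f$ contribute $o(1)$ to $\Esm|\Lambda|$, again by Cauchy--Schwarz. Averaging \eqref{key} finishes the proof.
\end{proof}

\section{The Hilbert function of a closed point}\label{hilbert}

We now prove Proposition \ref{nonfree}. For a closed point $x$, let $h_{x}(j)$ be the dimension over $k$ of the image of $R_{j}$ in $H^{0}(x,\cO(j))$. The next lemma is a form of the classical inequality for Hilbert functions of Cayley--Bacharach schemes \cite{GKR}. For a closed point its proof is very short.

\begin{lemma}\label{duality}
If $x$ is not free in degree $2b+c$, then $2h_{x}(b)+c\leq\deg x$.
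\end{lemma}

\begin{proof}
Let $L$ be the residue field of $x$. Trivialize $\cO(1)$ at $x$ by a coordinate that does not vanish there, and let $L_{j}\subset L$ be the image of $R_{j}$. These subspaces increase with $j$ and contain $1$. The products of $L_{i}$ and $L_{j}$ span $L_{i+j}$, and $L_{1}$ generates the $k$-algebra $L$.

If $L_{j}=L_{j+1}$, then $L_{j}$ is stable under multiplication by $L_{1}$, so $L_{j}=L$. By hypothesis $L_{2b+c}\neq L$. The dimensions therefore increase strictly up to degree $2b+c$, and
$$
h_{x}(b+c)\geq h_{x}(b)+c.
$$

Choose a nonzero linear form $\varphi:L\to k$ that vanishes on $L_{2b+c}$. Because $L$ is a field, the pairing $(y,z)\mapsto\varphi(yz)$ is nondegenerate. The subspaces $L_{b}$ and $L_{b+c}$ are orthogonal for it, so
$$
h_{x}(b)+h_{x}(b+c)\leq\deg x.
$$
The lemma follows from the two inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonfree}]
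Let $x\in\mathcal{B}_{n}$. Since $n\leq2N_{b}$ and $c\geq2$, Lemma \ref{duality} gives
$$
h_{x}(b)\leq\frac{n-c}{2}\leq N_{b}-1.
$$
The number of nonzero $u\in R_{b}$ that vanish at $x$ is therefore
$$
q^{N_{b}-h_{x}(b)}-1\geq\tfrac12\,q^{N_{b}-(n-c)/2}.
$$
Count the pairs $(y,u)$ where $y\in Z(\F_{q^{n}})$ lies over a point of $\mathcal{B}_{n}$, $u\in R_{b}$ is nonzero, and $u(y)=0$. Each $x\in\mathcal{B}_{n}\cap Z$ gives $\deg x$ points $y$, and there are fewer than $q^{N_{b}}$ choices of $u$. Hence
$$
\tfrac12\,q^{N_{b}-(n-c)/2}\sum_{x\in\mathcal{B}_{n}\cap Z}\deg x\ \leq\ q^{N_{b}}\max_{0\neq u\in R_{b}}\#(Z\cap V(u))(\F_{q^{n}}).\qedhere
$$
\end{proof}

\section{Extensions of large degree}\label{extensions}

When $A$ comes from a curve, the analytic rank can be removed from the statement. Let $X$ be a smooth, projective, geometrically connected curve over $k$, with function field $K_{0}$, and let $\mathcal{L}$ be a very ample line bundle on $X$. Embed $W=X\times\mathbb{P}^{1}$ by $\mathcal{L}\boxtimes\cO(1)$.

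For large $d$, an element $f\in R_{d}$ is a binary form of degree $d$ with coefficients in $H^{0}(X,\mathcal{L}^{d})$. If $f\in\cS_{d}$, then $K_{f}=k(C_{f})$ is the extension of $K_{0}$ of degree $d$ generated by a root of $f(z,1)$. Rank growth in similar extensions of $\mathbb{Q}$, of fixed degree, is studied by Lemke Oliver and Thorne \cite{LOT}.

\begin{corollary}
Every abelian variety $A$ of dimension $g$ over $K_{0}$ satisfies
$$
\limsup_{d\to\infty}\Esm\bigl(\rk A(K_{f})-\rk A(K_{0})\bigr)\leq33g.
$$
\end{corollary}

\begin{proof}
Let $X^{\circ}\subset X$ be a dense open set of good reduction. The K\"unneth formula gives
$$
H^{3}_{c}(X^{\circ}\times\mathbb{A}^{1},\cF)=H^{1}_{c}(X^{\circ},\cF)(-1).
$$
So $\rho$ is the order of vanishing of $L(A/K_{0},\cdot)$ at the central point.

The extension $K_{f}/K_{0}$ is separable unless the coefficient of $z$ in $f(z,1)$ vanishes. That has probability at most $q^{-d}$, and by \eqref{betti} such $f$ contribute $o(1)$ to the average.

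In the separable case, the Weil restriction of $A_{K_{f}}$ to $K_{0}$ is isogenous to $A\times P$ for some abelian variety $P$. The rank of $P(K_{0})$ is $\rk A(K_{f})-\rk A(K_{0})$, and the analytic rank of $P$ is $\rho_{f}-\rho$. Tate's inequality for $P$ bounds the first number by the second. Now apply Theorem \ref{main} with $m=2$ and $r=2g$.
\end{proof}

\section{The case of the geometric rank}

Twisting $\cF$ by a character of $\mathrm{Gal}(\overline{k}/k)$ of finite order moves the point at which zeros are counted. Theorem \ref{main} therefore also bounds the average rank of $A$ over $\F_{q^{j}}(C_{f})$ for each fixed $j$, with the constant multiplied by $j$ and $\rho$ replaced by the analytic rank over $\F_{q^{j}}K$. It gives no bound over $\overline{k}(C_{f})$. Every root of unity among the $\alpha_{j}$ may then contribute, and the orders of these roots of unity can grow with $d$.
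\medskip

Nor do we obtain the expected constant. For an elliptic curve with nonconstant $j$-invariant, the results for large $q$ suggest that the average of $\rho_{f}-\rho$ tends to $1/2$. To reach this value through \eqref{fejer} one would need $M/d^{m}\to\infty$. But a closed point of degree greater than $N_{d}$ is never free in degree $d$, so in that range one would have to find cancellation among the points that are not free.

\end{document}
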